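\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title{Counting closed nodal lines of Maass forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the nodal set of a Hecke--Maass cusp form of large frequency $\lambda$ on the modular surface, that is, of a Neumann or Dirichlet eigenfunction of the modular triangle. We prove that every such form has at least $\lambda^{1+\delta}$ closed nodal loops, where $\delta>0$ is an absolute constant. Earlier lower bounds for the number of nodal domains count nodal lines which end on the boundary of the triangle, and cannot exceed order $\lambda\log\lambda$. We also prove that, in neighborhoods of the cusp of area $\lambda^{-1+o(1)}$ which contain a growing number of Fourier modes, almost all forms converge locally to Berry's random wave and obey the Bogomolny--Schmit law for the number of nodal domains.
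\end{abstract}

\maketitle

\section{Introduction}

We study the nodal lines of the Neumann and Dirichlet eigenfunctions of the hyperbolic triangle $\Omega=\{x+iy: 0<x<\frac12,\ y>\sqrt{1-x^2}\}$:
\begin{equation}
\left\{\begin{array}{ll}
-y^2(\partial_x^2+\partial_y^2)\phi=(\frac14+\lambda^2)\phi & \mbox{in } \Omega,\\[4pt]
\partial_\nu\phi=0\quad(\mbox{resp. }\phi=0) & \mbox{on }\partial\Omega .
\end{array}\right.
\end{equation}
The billiard flow of $\Omega$ is ergodic, and the double of $\Omega$ is the modular surface $\mcal=SL_2(\Z)\backslash{\mathbb H}$. The nonconstant square integrable Neumann (resp. Dirichlet) eigenfunctions are the even (resp. odd) Maass cusp forms. By a \emph{form} we mean a nonzero real cusp form which is also an eigenfunction of the Hecke operators. We fix an orthogonal basis $\{\phi_j\}$ of forms, ordered by frequency.

Following Toth and Zelditch \cite{TZ}, we distinguish \emph{open nodal lines}, which end on the boundary, from \emph{closed nodal loops}, which are components of the nodal set that are smooth circles in the interior. They proved that an eigenfunction of a piecewise analytic plane domain has $O(\lambda)$ open nodal lines, whereas Courant's theorem leaves room for $O(\lambda^2)$ loops. As they point out, the predominance of loops is seen numerically \cite{BGS}, and is known for random waves \cite{NS1}. Our question is whether it can be proved for the actual eigenfunctions of a chaotic billiard.

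\begin{theo}\label{MAIN}
There is an absolute constant $\delta>0$ such that every form with sufficiently large $\lambda$ has at least $\lambda^{1+\delta}$ closed nodal loops in $\Omega$, and hence at least $\lambda^{1+\delta}$ nodal domains.
\end{theo}

The study of these nodal sets goes back to the computations of Hejhal and Rackner \cite{HR}. Assuming the Lindel\"of hypothesis, Ghosh, Reznikov and Sarnak \cite{GRS} obtained a power lower bound for the number of nodal domains of an even form which meet a compact segment of $\partial\Omega$. Unconditional results are due to Jung \cite{J} and Jang--Jung \cite{JJ}. For certain other chaotic surfaces with a boundary or a reflection, the number of nodal domains is known to tend to infinity along a sequence of density one \cite{JZ,Z}.

All of these arguments produce sign changes on the boundary and then apply Euler's formula. So they are limited by upper bounds of Toth--Zelditch type. Indeed, it is shown in \cite{GRS} that the number of nodal domains of an even form which touch $\partial\Omega$ is at least of order $\lambda$ and is $O(\lambda\log\lambda)$. To our knowledge, no lower bound beyond that order was known for any sequence of forms on $\mcal$. Combining this upper bound with Theorem \ref{MAIN} gives:

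\begin{cor}\label{COR}
The proportion of the nodal domains of an even form which touch $\partial\Omega$ is $O(\lambda^{-\delta}\log\lambda)$.
\end{cor}

We find the loops in the cusp. Put
\begin{equation}\label{AREA}
\kappa=\kappa(z)=\frac{\lambda}{2\pi y},\qquad\mbox{so that}\qquad dA=\frac{dx\,dy}{y^2}=\frac{2\pi}{\lambda}\,dx\,d\kappa .
\end{equation}
For $1\le X\le\lambda/2\pi$, let $\mcal_X=\{\kappa<X\}$. This is an embedded neighborhood of the cusp, of area $|\mcal_X|=2\pi X/\lambda$. Let $\ell(\phi,X)$ be the number of closed nodal loops in $\Omega\cap\mcal_X$, and let $N(\phi,X)$ be the number of nodal domains of $\phi$ on $\mcal$ which are contained in $\mcal_X$. Each loop is the outer boundary of a different nodal domain, so $\ell\le N$. The bound of Courant type is $N(\phi,X)=O(\lambda X)$; see Lemma \ref{FK}. Theorem \ref{MAIN} is the case $\epsilon=\frac12$, $X=\lambda^\delta$ of the following statement (after renaming $\delta$).

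\begin{theo}\label{LOCAL}
For each $\epsilon>0$ there are $\delta>0$ and $X_0$ such that, for every form and every $X$ with $X_0\le X\le\lambda^{\delta}$,
$$\lambda X^{1-\epsilon}\le\ell(\phi,X)\le N(\phi,X)\le C\lambda X .$$
\end{theo}

For almost all forms we obtain asymptotics. To state them, magnify $\phi$ around $z=x+iy$ to the scale of the wavelength:
$$\phi_z(w)=\phi\big(x+yw_1/\lambda+iye^{w_2/\lambda}\big),\qquad w\in\R^2 .$$
If $\mu$ is an even probability measure on the unit circle, let $G_\mu$ be the centered stationary Gaussian field on $\R^2$ with covariance $\hat\mu(w-w')$. For the uniform measure we write $G$; this is Berry's random wave. Nazarov and Sodin \cite{NS2} proved that the expected number of nodal domains of $G$ contained in the disc $B_R$ is asymptotic to $c_{NS}|B_R|$, with $c_{NS}>0$.

Berry's conjecture \cite{Be}, as formulated in \cite{ABL,I1}, says that $\phi_z$ converges in law to $G$ when $z$ is chosen at random. The conjecture of Bogomolny and Schmit \cite{BS}, taken with the constant of the random wave model, predicts $c_{NS}\lambda^2$ nodal domains per unit area. We prove both statements high in the cusp. Convergence in law always refers to $C^1(\R^2)$, with convergence on compact sets.

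\begin{theo}\label{BERRY}
Let $X=X(\lambda)\to\infty$ with $\log X=o(\log\lambda)$. There is a subsequence of $\{\phi_j\}$ of density one along which the following hold.
\begin{enumerate}
\item If $z$ is uniformly distributed in $\mcal_X$, then $\sigma\phi_z$ converges in law to $G$, for suitable constants $\sigma=\sigma(\phi)$.
\item $N(\phi,X)\sim c_{NS}\,\lambda^2|\mcal_X|=2\pi c_{NS}\,\lambda X$.
\end{enumerate}
\end{theo}

These theorems come from one limit theorem for thin horizontal bands. We normalize a form so that its Fourier expansion (see \cite{Iw}) reads
\begin{equation}\label{FOURIER}
\phi(x+iy)=\sqrt y\sum_{n\ge1}a(n)\,k(n/\kappa)\cos(2\pi nx-\vartheta),
\end{equation}
where $k(\xi)=(\lambda/2\pi)^{1/2}e^{\pi\lambda/2}K_{i\lambda}(\lambda\xi)$, the $a(n)$ are the Hecke eigenvalues, $a(1)=1$, and $\vartheta\in\{0,\frac\pi2\}$. The modes with $n<\kappa$ oscillate in $y$ and the others decay. For $\kappa>1$, $\kappa\notin\Z$ and $n<\kappa$, put
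$$\xi_n=\frac n\kappa,\qquad \eta_n=\sqrt{1-\xi_n^2},\qquad V=\sum_{n<\kappa}\frac{a(n)^2}{\eta_n},\qquad S(u)=\sum_{n\le u}a(n)^2,$$
and define a probability measure on the circle by
$$\mu_\kappa=\frac1{4V}\sum_{n<\kappa}\frac{a(n)^2}{\eta_n}\sum_{\pm,\pm}\delta_{(\pm\xi_n,\pm\eta_n)} .$$

We impose two conditions on the height. We call $\kappa$ \emph{$B$-balanced} for $\phi$ if
\begin{equation}\label{BAL}
\sum_{n<\kappa}a(n)^2\eta_n^{-3/2}\le B\,S(\kappa).
\end{equation}
We call $\kappa$ \emph{non-resonant to order $P$} if $\dist(\kappa,\Z)\ge1/\kappa$ and, for all $p\le P$ and all integer vectors $(m_n)_{n<\kappa}$ with $0<\sum|m_n|\le p$,
\begin{equation}\label{NONRES}
\Big|\sum_{n<\kappa}m_n\eta_n\Big|\ge\kappa^{-C_p},\qquad C_p=2^p(p+4).
\end{equation}
Finally, with $y=\lambda/2\pi\kappa$, let $\PP_\kappa$ be the law of the point $z=x+iye^{s/\lambda}$, where $(x,s)$ is uniform in $[0,1]\times[0,\lambda^{1/3}]$.

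\begin{theo}\label{CLT}
Fix $B$. Consider a sequence of forms $\phi$ and numbers $\kappa\to\infty$ with $\log\kappa=o(\log\lambda)$. Suppose that $\kappa$ is $B$-balanced for $\phi$ and non-resonant to an order $P\to\infty$, and that $\mu_\kappa\to\mu$ weakly. Then, under $\PP_\kappa$, the function $2(yV)^{-1/2}\phi_z$ converges in law to $G_\mu$.
\end{theo}

Hejhal and Rackner \cite{HR} explained the Gaussian behavior of Maass forms heuristically, by treating (\ref{FOURIER}) as a random series. In Theorem \ref{CLT} the form is fixed, and the randomness comes from the phases of the Bessel functions. The passage from few linear relations among the frequencies to Gaussian moments, and from there to nodal domains, is modeled on Bourgain's de-randomization for flat tori \cite{Bo,BW}. Loops are detected by the barrier method of \cite{NS1}. What the cusp supplies is a set of frequencies which move with the height, so that resonances can be avoided for every form. The Hecke relations then provide a height at which waves in several directions have comparable energy.

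Our results stop well short of the conjectured order $\lambda^2$, and they say nothing about a fixed compact part of $\mcal$. The exponent $\delta$ comes from a compactness argument, and we have not computed it.

In \S\ref{EX} we look at sums of a few plane waves. In \S\ref{AP} we approximate a form on a band by an almost periodic function, and in \S\ref{GROWTH} we study the growth of $S$. Theorems \ref{CLT}, \ref{LOCAL} and \ref{BERRY} are proved in \S\ref{PFCLT}, \S\ref{PFLOCAL} and \S\ref{PFBERRY} respectively. Constants never depend on the form.

\section{\label{EX}Examples}

A Gaussian limit does not by itself produce loops. The following examples show what else is needed.

\subsection{Two plane waves}
Let $\omega_1,\omega_2$ be non-parallel unit vectors, and put $u=\omega_1\cdot w$, $v=\omega_2\cdot w$. If $|A_1|>|A_2|$, then every nodal domain of $A_1\cos u+A_2\cos v$ contains one of the lines $u\in\pi\Z$, so there are no loops. Consequently, if $\mu$ is supported on $\{\pm\omega_1,\pm\omega_2\}$, then $G_\mu$ almost surely has no loops. A limit of this kind would occur if the mass of $a(n)^2$ were concentrated near a single value of $n/\kappa$. We shall have to rule this out.

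\subsection{Three plane waves}
A third direction suffices. Facts of this kind appear in \cite{I2,KW}; we prove the one we need. Let $\ocal_R$ be the set of $f\in C^1(\R^2)$ whose zero set has a component which is a circle in the open disc $B_R$, with $\nabla f\ne0$ on it. By the implicit function theorem, $\ocal_R$ is open. It increases with $R$.

\begin{lem}\label{BARRIER}
Suppose that the support of $\mu$ contains three distinct points in an arc of length $\pi/3$. Then $\PP(G_\mu\in\ocal_R)>0$ for some $R$.
\end{lem}

\begin{proof}
Call the points $\omega_1,\omega_2,\omega_3$, with $\omega_3=\alpha\omega_1+\beta\omega_2$ and $\alpha,\beta>0$. Then $|\alpha-\beta|<1<\alpha+\beta\le1/\cos\frac\pi6$, so
$$\gamma:=\tfrac12(\cos\pi\alpha+\cos\pi\beta)=\cos\tfrac{\pi(\alpha+\beta)}2\,\cos\tfrac{\pi(\alpha-\beta)}2<0 .$$
Use the coordinates $u,v$ above, and let $Q=\{|u|\le\pi,\ |v|\le\pi\}$. On $\partial Q$, the function $f=\cos u+\cos v$ is negative except at the four points $(\pm\pi,0)$, $(0,\pm\pi)$, where it vanishes. The function
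$$g=\cos(\alpha u+\beta v)+\tfrac14(\cos\pi\alpha-\cos\pi\beta)(\cos u-\cos v)$$
equals $\gamma$ at these four points. So for small $\epsilon>0$, the function $f+\epsilon g$ is positive at the origin and negative on $\partial Q$.

The support of the law of $G_\mu$ is the closure of its Cameron--Martin space. It contains $\cos(\omega\cdot w)$ for every $\omega$ in the support of $\mu$, because this function is a limit of $\mu$-averages of $\cos(\omega'\cdot w)$ over $\omega'$ near $\omega$. It therefore contains $f+\epsilon g$. Hence, with positive probability, $G_\mu(0)>0$ and $G_\mu<0$ on $\partial Q$.

The vector $(G_\mu(w),\nabla G_\mu(w))$ is a non-degenerate Gaussian. By Bulinskaya's lemma \cite[Ch.~6]{AW}, zero is almost surely a regular value of $G_\mu$. On the above event the zero set thus has a circle inside $Q$.
\end{proof}

\section{\label{AP}Almost periodic approximation in the cusp}

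\subsection{The Hecke eigenvalues}
The $a(n)$ are real, and they satisfy
\begin{equation}\label{HECKE}
a(m)a(n)=\sum_{d|(m,n)}a(mn/d^2).
\end{equation}
The bound of Kim and Sarnak \cite{KS} is $|a(n)|\le d(n)n^{7/64}$, where $d(n)$ is the number of divisors. We use it in the form
\begin{equation}\label{KS}
a(n)^2\le Cn^{1/4},\qquad a(2)^2\le5 .
\end{equation}

\subsection{The Bessel functions}
Let
$$H(\xi)=\int_\xi^1\sqrt{1-u^2}\,\frac{du}u\quad(0<\xi<1),\qquad J(\xi)=\int_1^\xi\sqrt{u^2-1}\,\frac{du}u\quad(\xi>1).$$
The uniform asymptotics of $K_{i\lambda}$ \cite{Ba,BST} give, for $\lambda\ge1$ and $\lambda|1-\xi|^{3/2}\ge1$,
\begin{align}
k(\xi)&=(1-\xi^2)^{-1/4}\Big\{\cos\big(\lambda H(\xi)-\tfrac\pi4\big)+O\big(\lambda^{-1}(1-\xi)^{-3/2}\big)\Big\}, &&\xi<1,\label{OSC}\\
|k(\xi)|&\le C(\xi^2-1)^{-1/4}e^{-\lambda J(\xi)}, &&\xi>1.\label{DECAY}
\end{align}
For $n<\kappa$ we put
$$b_n=\frac{2a(n)}{\sqrt{\eta_nV}},\qquad \beta_n=\lambda H(\xi_n)-\frac\pi4 .$$
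Then $\sum b_n^2=4$, $\sum|b_n|\le2\sqrt\kappa$, and
\begin{equation}\label{COV}
\hat\mu_\kappa(w)=\frac14\sum_{n<\kappa}b_n^2\cos(\xi_nw_1)\cos(\eta_nw_2).
\end{equation}

\begin{lem}\label{APPROX}
Let $\lambda$ be large, $2\le\kappa\le\lambda^{1/20}$, $\dist(\kappa,\Z)\ge1/\kappa$, and $y=\lambda/2\pi\kappa$. Then for all $x$ and all $|s|\le2\lambda^{1/3}$,
$$\frac{2\,\phi(x+iye^{s/\lambda})}{\sqrt{yV}}=\sum_{n<\kappa}b_n\cos(2\pi nx-\vartheta)\cos(\beta_n-\eta_ns)+O(\kappa^{3/2}\lambda^{-1/3}).$$
\end{lem}

\begin{proof}
In the $n$th term of (\ref{FOURIER}), the argument of $k$ is $\xi=(n/\kappa)e^{s/\lambda}$. Since $|1-n/\kappa|\ge\kappa^{-2}$ and $|s/\lambda|\le2\lambda^{-2/3}$, we have $|1-\xi|\ge\frac12\kappa^{-2}$, and $\xi<1$ exactly when $n<\kappa$.

If $n>\kappa$, then $J(\xi)\ge c\kappa^{-3}\xi$. By (\ref{KS}), (\ref{DECAY}) and $V\ge1$, these terms contribute $O(\sum_n n^{1/8}\kappa^{1/2}e^{-c\lambda\kappa^{-4}n})=O(\lambda^{-1})$.

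Let $n<\kappa$. The function $\tau\mapsto H(\xi_ne^\tau)$ has derivative $-\eta_n$ at $\tau=0$, and its second derivative is $O(\kappa)$ in our range. Hence
$$\lambda H(\xi)-\tfrac\pi4=\beta_n-\eta_ns+O(\kappa\lambda^{-1/3}).$$
Also $e^{s/2\lambda}(1-\xi^2)^{-1/4}=\eta_n^{-1/2}(1+O(\kappa^2\lambda^{-2/3}))$, and the remainder inside the braces in (\ref{OSC}) is $O(\kappa^3/\lambda)$. So the $n$th term has the stated form, with an error $O(|b_n|\kappa\lambda^{-1/3})$. Summing over $n$ proves the lemma.
\end{proof}

\subsection{The area of a nodal domain}
The Faber--Krahn inequality fails for general subdomains of a cusp, but it does hold for the nodal domains of cusp forms.

\begin{lem}\label{FK}
Every nodal domain $D\subset\mcal_X$ has area $|D|\ge c\lambda^{-2}$. Consequently $N(\phi,X)\le C\lambda X$.
\end{lem}

\begin{proof}
Let $f=\phi{\bf 1}_D$, regarded as a function on $(\R/\Z)\times(0,\infty)$. In the hyperbolic $L^2$ norms, $\|\nabla f\|^2=(\frac14+\lambda^2)\|f\|^2$. Since $\phi$ has mean zero on each closed horocycle, $f$ vanishes somewhere on each of them. Therefore
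\begin{align*}
\int\sup_x\frac{f^2}y\,dy&\le2\iint\frac{|ff_x|}y\,dx\,dy\le C\lambda\|f\|^2,\\
\int\sup_y\frac{f^2}y\,dx&\le\iint\Big(\frac{2|ff_y|}y+\frac{f^2}{y^2}\Big)dx\,dy\le C\lambda\|f\|^2 .
\end{align*}
The product of the two left sides is at least $\int f^4\,dA$. By Cauchy--Schwarz, $\|f\|^4\le|D|\int f^4\,dA\le C|D|\lambda^2\|f\|^4$.
\end{proof}

\section{\label{GROWTH}Growth of the Fourier coefficients}

We need information on $S(u)$ for $u=\lambda^{o(1)}$. For an individual form, such sums are far too short for the Rankin--Selberg method, so we work with the Hecke relations instead.

\subsection{Individual forms}
The first estimate uses the identity $a(p)^2-a(p^2)=1$, familiar from the amplification method. It implies $a(p)^2+a(p^2)^2\ge\frac34$ for every prime $p$. Let $\pi(u)$ be the number of primes up to $u$.

\begin{lem}\label{LOWER}
For $U\ge1$ and $Z\ge2$,
$$S(UZ)\ge\frac34\cdot\frac{\pi(\sqrt Z)-\log_2U}{\log_2(UZ)}\,S(U).$$
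In particular, $S(Z)\ge cZ^{1/2}/\log^2Z$.
\end{lem}

\begin{proof}
If $n\le U$, $p\le\sqrt Z$ and $p\nmid n$, then $a(pn)^2+a(p^2n)^2\ge\frac34a(n)^2$. Each $n$ admits at least $\pi(\sqrt Z)-\log_2U$ such primes. An integer $m\le UZ$ occurs as $pn$ or $p^2n$, with $p\nmid n$, at most once for each of its prime factors, and so at most $\log_2(UZ)$ times. The last assertion is the case $U=1$.
\end{proof}

Let $T(Y)=S(2Y)-S(Y)$. We next select a scale at which $T$ controls the sum over a much longer range. This is the device of P\'olya peaks from the theory of entire functions.

\begin{lem}\label{PEAK}
For $0<\epsilon<1$ there is $C_\epsilon$ with the following property. If $X$ is large in terms of $\epsilon$, then for every form there is $Y\in[X^{1-\epsilon},X/200]$ such that
\begin{equation}\label{PEAKEQ}
S(128Y)\le C_\epsilon T(Y),\qquad\sum_{4Y<n\le32Y}a(n)^2\ge\frac{T(Y)}{72}.
\end{equation}
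\end{lem}

\begin{proof}
Put $Y_0=X^{1-\epsilon/2}$ and $A=4/\epsilon$. For $Y\in\{\frac12,1,2,4,\dots\}$ consider
$$\Phi(Y)=T(Y)\,Y^{-1/4}\min\{1,(Y_0/Y)^A\}.$$
We have $\Phi(\frac12)\ge1$, and $\Phi(Y)\le CY(Y_0/Y)^A$ by (\ref{KS}). So $\Phi$ attains its maximum at some $Y$, and
$$Y\le CY_0^{A/(A-1)}=CX^{(1-\epsilon/2)/(1-\epsilon/4)}\le X/200 .$$
For dyadic $Y'$, maximality gives
$$T(Y')\le\left\{\begin{array}{ll}(Y'/Y)^{1/4}\,T(Y),& Y'\le\max(Y,Y_0),\\[3pt] (Y'/Y)^{A+1/4}\,T(Y),& Y'\ge Y.\end{array}\right.$$
Summing over $Y'\le64Y$ proves the first inequality in (\ref{PEAKEQ}).

Suppose that $Y<X^{1-\epsilon}$, and put $Z=Y_0/2Y\ge\frac12X^{\epsilon/2}$. Summing over $Y'\le Y_0$ gives $S(Y_0)\le CZ^{1/4}S(2Y)$. But Lemma \ref{LOWER} gives $S(Y_0)\ge cZ^{1/2}S(2Y)/\log^2X$, which is a contradiction for large $X$. Hence $Y\ge X^{1-\epsilon}$.

Finally, $a(n)=a(2)a(2n)-a(4n)$ by (\ref{HECKE}), so
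$$a(n)^2\le6\big(a(2n)^2+a(4n)^2\big).$$
Thus $T(Y)$ is at most $6$ times the sum of $a(n)^2$ over $(2Y,8Y]$, and that sum is at most $12$ times the sum over $(4Y,32Y]$.
\end{proof}

Most heights are balanced. Indeed,
$$\int_n^U\Big(1-\frac{n^2}{\kappa^2}\Big)^{-3/4}d\kappa\le\int_n^U\Big(\frac U{\kappa-n}\Big)^{3/4}d\kappa\le4U,$$
and therefore
\begin{equation}\label{BALAV}
\int_0^U\sum_{n<\kappa}a(n)^2\eta_n^{-3/2}\,d\kappa\le4U\,S(U).
\end{equation}
At a balanced height no single mode matters. We have $V\ge S(\kappa)$ and $a(n)^2/\eta_n=(a(n)^2)^{1/3}(a(n)^2\eta_n^{-3/2})^{2/3}$. So (\ref{BAL}), (\ref{KS}) and Lemma \ref{LOWER} give
\begin{equation}\label{ATOM}
\max_{n<\kappa}b_n^2\le4B^{2/3}\max_{n<\kappa}\Big(\frac{a(n)^2}{S(\kappa)}\Big)^{1/3}\le CB^{2/3}\Big(\frac{\log^2\kappa}{\kappa^{1/4}}\Big)^{1/3}.
\end{equation}

\subsection{Almost all forms}
The next proposition is needed only for Theorem \ref{BERRY}. Write $\E_L$ for the average over the $\phi_j$ with $\lambda_j\le L$. We use the following consequence of the trace formula, which is due to Sarnak \cite{S} for fixed $n$ and is proved with a power saving in \cite{LW,MT}. There are constants $A,b>0$ such that
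\begin{equation}\label{TRACE}
\E_L\,a(n)=n^{-1/2}\,{\bf 1}_{\{n\text{ is a square}\}}+O(n^AL^{-b}).
\end{equation}

\begin{prop}\label{REG}
Let $X=X(\lambda)$ be as in Theorem \ref{BERRY}. Along a subsequence of forms of density one,
\begin{equation}\label{RV}
S(uX)/S(X)\to u\qquad\mbox{uniformly for }0\le u\le1 .
\end{equation}
\end{prop}

\begin{proof}
Let $L_1=L^{b/(4A+4)}$. By (\ref{HECKE}) and (\ref{TRACE}), if $1\le U\le L_1$ and $|c_d|\le1$, then
\begin{equation}\label{MS}
\E_L\Big|\sum_{d\le U}c_d\,a(d^2)\Big|^2\le\sum_{d,e\le U}\ \sum_{f|(d,e)^2}\frac f{de}+O(1)\le CU\log^3(2U)\le CU^{6/5}.
\end{equation}
Here we used $\sum_{f|g^2}f\le Cg^2\log(2g)$ and $\sum_{d,e\le U}(d,e)^2/de\le CU\log^2(2U)$.

Put $\gamma=\sum_{d\le L_1}a(d^2)/d$. Since $a(n)^2=\sum_{d|n}a(d^2)$, we have
$$\frac{S(U)}U-\gamma=-\frac1U\sum_{d\le U}a(d^2)\Big\{\frac Ud\Big\}-\sum_{U<d\le L_1}\frac{a(d^2)}d ,$$
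where the braces denote the fractional part. By (\ref{MS}) and a dyadic decomposition, the mean square of this difference is $O(U^{-4/5})$.

Fix a large integer $i_0$, and let $U_i=i^4$ for $i\ge i_0$. By Chebyshev's inequality, all but a proportion $O(i_0^{-3/5})$ of the forms with $\lambda_j\le L$ satisfy
$$|S(U_i)/U_i-\gamma|\le U_i^{-1/5}\qquad\mbox{whenever }U_{i_0}\le U_i\le L_1 .$$
Next, $S(U)\ge\sum_{p\le U}a(p)^2=\pi(U)+\sum_{p\le U}a(p^2)$. By (\ref{MS}) again, after discarding another proportion $O(i_0^{-3/5})$ we have $S(U_{i_0})\ge\frac12\pi(U_{i_0})$, and hence $\gamma\ge c/\log i_0$. Since $S$ is monotone and $U_{i+1}/U_i=1+O(1/i)$, the remaining forms satisfy
$$S(U)=\gamma U\big(1+O(i_0^{-1/2})\big)\qquad\mbox{for all }U_{i_0}\le U\le L_1/2 .$$

Fix $u\in(0,1]$. For large $\lambda_j\le L$, both $uX(\lambda_j)$ and $X(\lambda_j)$ lie in this range. As $i_0$ is arbitrary, for each $\epsilon>0$ the forms with $|S(uX)/S(X)-u|>\epsilon$ have density zero. A diagonal argument gives a subsequence of density one along which $S(uX)/S(X)\to u$ for every rational $u\in(0,1]$. Uniformity follows from monotonicity.
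\end{proof}

\section{\label{PFCLT}Proof of Theorem \ref{CLT}}

\subsection{Non-resonant heights}
We first check that condition (\ref{NONRES}) excludes few heights.

\begin{lem}\label{DIOPH}
For integers $L\ge\max(P,2)$, the set of $\kappa\in(L,L+1)$ which fail to be non-resonant to order $P$ has measure at most $C(P)/L$.
\end{lem}

\begin{proof}
The condition $\dist(\kappa,\Z)\ge1/\kappa$ excludes a set of measure at most $2/L$. Fix $p\le P$ and a vector $m$ with $0<\sum|m_n|\le p$. Let its support be $n_1<\dots<n_r\le L$, so that $r\le p$. The product
$$Q(\kappa)=\prod_{\sigma\in\{\pm1\}^r}\ \sum_{i=1}^r\sigma_im_{n_i}\sqrt{\kappa^2-n_i^2}$$
is even in each square root. It is therefore a polynomial in $\kappa$ with integer coefficients and of degree at most $2^p$. Each factor is analytic on $(n_r,\infty)$, and its derivative is unbounded as $\kappa\downarrow n_r$. So no factor vanishes identically, and $Q\ne0$.

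Let $\rho=L^{-p-1}$, and discard the $\kappa$ which lie within $\rho$ of a complex root of $Q$. They have measure at most $2^{p+1}\rho$. For the others, $|Q(\kappa)|\ge\rho^{2^p}$, because the leading coefficient of $Q$ is a nonzero integer. Every factor of $Q$ is at most $p\kappa\le\kappa^2$ in absolute value, and one of them is $\kappa\sum m_n\eta_n$. Hence
$$\Big|\sum m_n\eta_n\Big|\ge\kappa^{-1}\kappa^{-(p+1)2^p}\kappa^{-2\cdot2^p}\ge\kappa^{-C_p}.$$
There are at most $(3L)^p$ vectors $m$, so the total measure discarded for this $p$ is at most $2^{p+1}3^p/L$.
\end{proof}

\subsection{Tightness}
Let $F=2(yV)^{-1/2}\phi_z$, where $z=x+iye^{s/\lambda}$. Since $\kappa=\lambda^{o(1)}$, Lemma \ref{APPROX} gives
\begin{equation}\label{MODEL}
F(w)=\sum_{n<\kappa}b_n\cos(2\pi nx-\vartheta+\xi_nw_1)\cos(\beta_n-\eta_ns-\eta_nw_2)+o(1),
\end{equation}
uniformly in $(x,s)$ and for $w$ in compact sets. By orthogonality in $x$, we get $\E F(w)^2\le2+o(1)$, where $\E$ denotes expectation under $\PP_\kappa$. Moreover, $F$ solves
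$$\big(e^{2w_2/\lambda}\partial_1^2+\partial_2^2-\lambda^{-1}\partial_2+1+\tfrac14\lambda^{-2}\big)F=0 .$$
Interior elliptic estimates give $\E\|F\|_{C^2(B_R)}^2\le C_R$. So the laws of $F$ are tight in $C^1(\R^2)$, and it remains to identify the limits of the finite dimensional distributions.

\subsection{Moments}
Fix points $w^1,\dots,w^q$ and real numbers $c_1,\dots,c_q$. By (\ref{MODEL}), $\sum c_iF(w^i)=W+o(1)$ uniformly, where
$$W=\sum_{n<\kappa}b_n\operatorname{Re}\big(A_n(x)e^{i(\beta_n-\eta_ns)}\big)$$
and
$$A_n(x)=\sum_{l=1}^qc_l\cos(2\pi nx-\vartheta+\xi_nw_1^l)\,e^{-i\eta_nw_2^l}.$$
Let $W'$ be the same sum with the phases $\beta_n-\eta_ns$ replaced by independent random variables $\theta_n$, uniform on $[0,2\pi]$.

Fix $x$ and an integer $p\ge1$. The power $W^p$ is a linear combination of the exponentials $e^{i\sum m_n(\beta_n-\eta_ns)}$ with $\sum|m_n|\le p$. The absolute values of its coefficients add up to at most $(C\sqrt\kappa)^p$. The term with $m=0$ is exactly the $p$th moment of $W'$. Once $P\ge p$, condition (\ref{NONRES}) shows that each of the other exponentials has mean at most $2\kappa^{C_p}\lambda^{-1/3}$ in absolute value over $0\le s\le\lambda^{1/3}$. Thus the $p$th moments of $W$ and $W'$ differ by
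$$O\big(\kappa^{C_p+p/2}\lambda^{-1/3}\big)=o(1),$$
uniformly in $x$.

For fixed $x$, the variable $W'$ is a sum of independent centered terms. Its variance is
$$v(x)=\frac12\sum_{n<\kappa}b_n^2|A_n(x)|^2=O(1).$$
For $r\ge3$ its $r$th cumulant is $O(\sum|b_n|^r)$, which tends to zero by (\ref{ATOM}). So its moments agree, up to $o(1)$, with those of a centered Gaussian of variance $v(x)$.

Now $|A_n(x)|^2$ is a constant plus a bounded combination of $e^{\pm4\pi inx}$. Writing $\bar v=\int_0^1v\,dx$, we obtain from (\ref{ATOM})
$$\int_0^1|v(x)-\bar v|^2\,dx\le C\sum b_n^4\to0 .$$
By (\ref{COV}),
$$\bar v=\sum_{i,l}c_ic_l\,\hat\mu_\kappa(w^i-w^l)\longrightarrow\sum_{i,l}c_ic_l\,\hat\mu(w^i-w^l).$$
Hence all the moments of $W$ converge to those of $\sum c_iG_\mu(w^i)$. A Gaussian law is determined by its moments, so the theorem follows. \qed

\section{\label{PFLOCAL}Closed loops: Proof of Theorems \ref{MAIN} and \ref{LOCAL}}

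The upper bound in Theorem \ref{LOCAL} is Lemma \ref{FK}. Suppose that the lower bound fails for some $\epsilon\in(0,1)$. Then for every $i$ there are a form and a number $X$ with $i\le X\le\lambda^{1/i}$ which violate it. We thus have a sequence with
\begin{equation}\label{CONTRA}
X\to\infty,\qquad\log X=o(\log\lambda),\qquad\ell(\phi,X)<\lambda X^{1-\epsilon}.
\end{equation}

\subsection{Good heights}
Apply Lemma \ref{PEAK} with $\epsilon/2$ in place of $\epsilon$. We obtain $Y\in[X^{1-\epsilon/2},X/200]$ satisfying (\ref{PEAKEQ}), with a constant $C_1$ which is fixed along the sequence.

For $\kappa\in[64Y,128Y]$ we have $S(128Y)\le C_1T(Y)\le C_1S(\kappa)$. By (\ref{BALAV}), the $\kappa$ in this interval which are not $B$-balanced, with $B=32C_1$, have measure at most $16Y$. By Lemma \ref{DIOPH}, we can let $P\to\infty$ so slowly that the $\kappa$ which fail to be non-resonant to order $P$ have measure $o(Y)$. Call the remaining $\kappa\in[64Y,128Y]$ \emph{good}. Eventually the good $\kappa$ have measure at least $32Y$.

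For good $\kappa$ we have $V\le BS(\kappa)\le BC_1T(Y)$. By (\ref{PEAKEQ}), the measure $\mu_\kappa$ gives mass at least $(72BC_1)^{-1}$ to each of the two sets of points $(\xi,\eta)$ of the circle defined by
\begin{equation}\label{TWO}
Y/\kappa\le|\xi|\le2Y/\kappa\qquad\mbox{and}\qquad4Y/\kappa\le|\xi|\le32Y/\kappa .
\end{equation}

\begin{lem}\label{UNIF}
There are $R$ and $c>0$ such that, far enough along the sequence, $\PP_\kappa(\phi_z\in\ocal_R)\ge c$ for every good $\kappa$.
\end{lem}

\begin{proof}
Otherwise we can find a subsequence and good heights $\kappa$ such that $\PP_\kappa(\phi_z\in\ocal_R)\to0$ for every $R$. After passing to a further subsequence, $\mu_\kappa\to\mu$ and $Y/\kappa\to\rho\in[\frac1{128},\frac1{64}]$. By (\ref{TWO}) and the symmetry of $\mu$, its support contains points $(-\xi,\eta)$, $(\xi,\eta)$, $(\xi',\eta')$ with $\eta,\eta'>0$ and
$$0<\rho\le\xi\le2\rho<4\rho\le\xi'\le\tfrac12 .$$
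These three points lie in an arc of length $\pi/3$. By Lemma \ref{BARRIER}, $\PP(G_\mu\in\ocal_R)>0$ for some $R$. The set $\ocal_R$ is open and is invariant under multiplication by positive constants. Hence Theorem \ref{CLT} gives
$$\liminf\PP_\kappa(\phi_z\in\ocal_R)\ge\PP(G_\mu\in\ocal_R)>0,$$
a contradiction.
\end{proof}

\subsection{Counting}
Let $E$ be the set of $z=x+iy$ with $0\le x\le1$ and $32Y\le\kappa(z)\le128Y$, such that $\phi_z\in\ocal_R$ and $\dist(x,\frac12\Z)>R/Y$. The last condition has probability $1-O(R/Y)$ under each $\PP_\kappa$, so $\PP_\kappa(E)\ge c/2$ for good $\kappa$. The point with parameters $(x,s)$ in the band of $\kappa$ has $\kappa(z)=\kappa e^{-s/\lambda}$. Integrating over the good $\kappa$ and using (\ref{AREA}), we get
$$|E|\ge c'\,Y/\lambda .$$

For each $z\in E$, there is a smooth closed component of the nodal set within hyperbolic distance $2R/\lambda$ of $z$. The $x$-coordinate of a point of this component differs from that of $z$ by at most $R/2\pi\kappa(z)<R/Y$. So the component does not meet the lines $x\in\frac12\Z$. It lies in $\mcal_X$, because $128Y\le0.64X$. It is therefore a closed nodal loop in $\Omega\cap\mcal_X$, or the mirror image of one.

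The points $z$ which give rise to a given loop have total area at most $CR^2\lambda^{-2}$. Hence
$$\ell(\phi,X)\ge c''\lambda Y\ge c''\lambda X^{1-\epsilon/2}.$$
This contradicts (\ref{CONTRA}). Theorem \ref{LOCAL} is proved, and Theorem \ref{MAIN} follows. \qed

\section{\label{PFBERRY}Random waves: Proof of Theorem \ref{BERRY}}

We work along the subsequence of Proposition \ref{REG}.

\subsection{The local limit}
Choose $\kappa$ uniformly in $(0,X)$, and then choose $z$ according to $\PP_\kappa$. By (\ref{AREA}), the law of $z$ is within $O(\lambda^{-2/3})$, in total variation, of the normalized area on $\mcal_X$. So it suffices to consider this law.

Fix $\epsilon>0$ and put $B=8\epsilon^{-2}$. By (\ref{RV}), eventually $S(\kappa)\ge\frac\epsilon2S(X)$ for all $\kappa\ge\epsilon X$. By (\ref{BALAV}) and Lemma \ref{DIOPH}, all $\kappa\in(0,X)$ outside a set of measure $3\epsilon X$ are larger than $\epsilon X$, are $B$-balanced, and are non-resonant to an order $P\to\infty$.

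Choose one such $\kappa$ for each form, in any way. By (\ref{RV}), the measures $S(\kappa)^{-1}\sum_{n<\kappa}a(n)^2\delta_{\xi_n}$ converge to Lebesgue measure on $[0,1]$. By (\ref{BAL}), for every $\theta>0$,
$$\sum_{\eta_n<\theta}a(n)^2/\eta_n\le B\theta^{1/2}S(\kappa).$$
We may therefore insert the weight $1/\eta_n$ and pass to the limit. The result is $(1-\xi^2)^{-1/2}d\xi$, which is arc length. Thus $\mu_\kappa$ converges to the uniform measure, and
$$yV\sim\frac\lambda{2\pi\kappa}\cdot\frac\pi2\,S(\kappa)\sim\frac{\lambda S(X)}{4X}.$$
The right side does not depend on $\kappa$. Put $\sigma=4(X/\lambda S(X))^{1/2}$. By Theorem \ref{CLT}, $\sigma\phi_z$ converges in law to $G$ under $\PP_\kappa$. Since the choice of $\kappa$ was arbitrary, the convergence is uniform over the admissible $\kappa$. Averaging in $\kappa$ and letting $\epsilon\to0$ proves part (1).

\subsection{The number of nodal domains}
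We use the integral geometric argument of \cite{NS2}. For $f\in C^1(\R^2)$ with $f(0)\ne0$, let $D(f)$ be the nodal domain containing the origin, and put $h(f)=1/|D(f)|$. By the Euclidean Faber--Krahn inequality, $h(G)\le C_0$ almost surely. We take $C_0$ so large that, in addition, the areas in Lemma \ref{FK} are at least $(C_0\lambda^2)^{-1}$.

Define two truncations of $h$, both with values in $[0,C_0]$.
\begin{itemize}
\item $h_R^-(f)=\min(C_0,h(f))$ if $\overline{D(f)}\subset B_R$, and $h_R^-(f)=0$ otherwise.
\item $h_R^+(f)$ is the minimum of $C_0$ and the reciprocal area of the component of the origin in $B_R\cap\{f\ne0\}$.
\end{itemize}
If $f(0)=0$, put $h_R^-=0$ and $h_R^+=C_0$. Then $h_R^+$ is upper semicontinuous. Also, $h_R^-$ is lower semicontinuous at every $f$ which has zero as a regular value, and hence almost surely at $G$.

Let $N_R$ be the number of nodal domains of $G$ contained in $B_R$. By the Kac--Rice formula, the expected number of nodal domains which meet $\partial B_R$ is $O(R)$. Integrate over $w\in B_R$ the reciprocal area of the nodal domain containing $w$. By stationarity,
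$$\E N_R\le|B_R|\,\E h(G)\le\E N_R+CR,\qquad|B_R|\,\E\big(h(G)-h_{3R}^-(G)\big)\le CR .$$
Hence $\E h(G)=c_{NS}$, and $\E h_R^-(G)\to c_{NS}$ as $R\to\infty$. By dominated convergence, $\E h_R^+(G)\to c_{NS}$ as well.

For $z\in\mcal_X$, let $D_z$ be the nodal domain of $\phi$ containing $z$. Put $\Psi(z)=(\lambda^2|D_z|)^{-1}$ if $D_z\subset\mcal_X$, and $\Psi(z)=0$ otherwise. Then $\Psi\le C_0$, and for $z$ uniform in $\mcal_X$,
$$N(\phi,X)=\lambda^2|\mcal_X|\,\E\Psi(z).$$
Fix $R$. With probability $1-o(1)$ we have $R<\kappa(z)<Xe^{-R/\lambda}$. For such $z$, the map used to define $\phi_z$ embeds $B_R$ in $\mcal_X$ and multiplies areas by $(1+o(1))\lambda^{-2}$. Therefore
$$h_R^-(\sigma\phi_z)-o(1)\le\Psi(z)\le h_R^+(\sigma\phi_z)+o(1).$$
By part (1) and semicontinuity,
$$\E h_R^-(G)\le\liminf\E\Psi\le\limsup\E\Psi\le\E h_R^+(G).$$
Letting $R\to\infty$ gives $\E\Psi\to c_{NS}$, which is part (2). \qed

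\end{document}
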